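\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fp}{mod}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathscr T}
\newcommand{\D}{\mathscr D}
\newcommand{\N}{\mathscr N}
\newcommand{\St}{\mathscr S}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\E}{\mathscr E}
\newcommand{\Q}{\mathscr Q}
\newcommand{\HH}{\mathbf H}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Tri}{\mathbf{Tri}}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{lem}[thm]{\sc Lemma}
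\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem*{theo}{\sc Theorem}
\newtheorem*{question}{\sc Question}
\theoremstyle{definition}
\newtheorem*{defs}{\sc Definition}
\newtheorem*{exs}{\sc Examples}

\begin{document}

\title{Triangulated Categories and K-theory: the Localization Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $K$-theory spectrum is attached to every small triangulated category, functorially in all exact functors and without the use of any enhancement. Every Verdier quotient is shown to give a fibration sequence. For the homotopy category of a dg category the spectrum is Weibel's homotopy $K$-theory, so for the bounded derived category of a noetherian abelian category it is Quillen's $K$-theory. In particular, triangulated d\'erivateurs have a $K$-theory which satisfies additivity and localization, and comparison for such abelian categories.
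\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We construct higher $K$-groups of triangulated categories for which the localization theorem holds. No model, d\'erivateur or other enhancement enters the definition.

A thick subcategory $\T'$ of a triangulated category $\T$ gives an exact sequence
$$K_0(\T')\to K_0(\T)\to K_0(\T/\T')\to0,$$
and it is an old problem to continue such a sequence to the left. Neeman defined several $K$-theory spaces for triangulated categories (see~\cite{N3}), but they do not come with a localization theorem. Schlichting~\cite{S1} proved that no functor on triangulated categories can satisfy localization and also recover Quillen's $K(\E)$ from $D^b(\E)$ for every exact category $\E$.

Maltsiniotis~\cite{Ma} and Garkusha~\cite{G} therefore turned to d\'erivateurs. Three properties were conjectured for their $K$-theory: additivity, localization, and comparison with Quillen's theory. Garkusha proved that $K(\E)$ is a retract of it when $\E$ is a subcategory of an abelian category to which the Resolution Theorem applies. Additivity was established by Cisinski and Neeman~\cite{CN} and by Coley~\cite{Co}, and comparison for $K_1$ by Muro~\cite{Mu1}. However, Muro and Raptis~\cite{MR1} showed that localization and comparison are incompatible for this theory too. Their variant~\cite{MR2} agrees with Waldhausen's $K$-theory but is not invariant under equivalences of d\'erivateurs, and by To\"en and Vezzosi~\cite{TV} Waldhausen's $K$-theory does not factor through the 2-category of d\'erivateurs.

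The counterexamples of~\cite{S1,MR1} compare the rings $\Z/p^2$ and $\mathbf F_p[\varepsilon]/\varepsilon^2$, so they depend on the sensitivity of $K$-theory to nilpotents. Weibel's homotopy $K$-theory $\KH$~\cite{W} ignores nilpotents and agrees with $K$-theory for regular noetherian schemes. We show that when $K$ is replaced by $\KH$, Verdier's axioms alone suffice.

\begin{theo}
There is a functor $\K$ from the $(2,1)$-category of small triangulated categories and exact functors to the $\infty$-category of spectra with the following properties.

$(1)$ For every triangulated category $\T$ and every thick subcategory $\T'$,
$$\K(\T')\to\K(\T)\to\K(\T/\T')$$
is a fibration sequence. Thus the groups $\K_n=\pi_n\K$, $n\in\Z$, fit into a natural long exact sequence
$$\cdots\to\K_{n+1}(\T/\T')\to\K_n(\T')\to\K_n(\T)\to\K_n(\T/\T')\to\cdots$$

$(2)$ If $\T$ is the homotopy category of a pretriangulated dg category $\X$, then $\K(\T)\simeq\KH(\X)$, naturally in $\X$.

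$(3)$ $\K$ commutes with filtered colimits and is invariant under idempotent completion. There is a natural homomorphism $K_0(\T)\to\K_0(\T)$.
\end{theo}

Part (1) is the main result. It covers triangulated categories which have no model~\cite{MSS,RV}. Likewise, $\K$ is defined on exact functors which do not lift to models, such as the one in~\cite{RVN}. For d\'erivateurs we obtain the following.

\begin{theo}
The functor $\mathbf B\mapsto\K(\mathbf B_0)$ on triangulated d\'erivateurs, where $\mathbf B_0$ is the underlying triangulated category, satisfies additivity and localization. On the d\'erivateur $\mathbf D^b(\E)$ of an exact category its value is $\KH(\E)$. This is Quillen's $K(\E)$ if $\E$ is a subcategory of a noetherian abelian category to which the Resolution Theorem applies.
\end{theo}

The spectrum $\K(\T)$ is the cofibre of a map
$$\rho:\KH(D^b(\fp\T))\to\KH(\Perf\T).$$
Here $\fp\T$ is Freyd's abelian envelope, and $\Perf\T$ consists of the perfect complexes over the additive category $\T$. On $\pi_0$ the map $\rho$ sends the module defined by a triangle $X\to Y\to Z\to\Sigma X$ to $[X]-[Y]+[Z]$. This assignment is not given by a functor, because cones are not functorial. We obtain $\rho$ instead from Heller's description~\cite{He} of a triangulation as an isomorphism between two functors on the stable category of $\fp\T$. That isomorphism exists only in a homotopy category, and we prove that $\KH$ turns it into a canonical homotopy nevertheless.

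Two substantial results on $\KH$ are used: the theorem of Land and Tamme~\cite{LT} that it is truncating, and Efimov's recent theorem of the heart~\cite{E}. The resolution of a stable category by an additive and an abelian one in section~\ref{iso} is known; see~\cite{N4,Kl,RSW}. The problem of lifting Heller's isomorphism to a coherent one, which we bypass, is studied by Muro~\cite{Mu2}.

\section{Preliminaries}

\subsection{Notations}
Triangulated categories are essentially small. Together with exact functors and isomorphisms of exact functors (natural isomorphisms commuting with suspension) they form a $(2,1)$-category $\Tri$. The suspension of a triangulated category $\T$ is denoted by $\Sigma$, and we put $\sigma=\Sigma^{-1}$.

Dg categories are taken over $\Z$ and are treated as $\Z$-linear $\infty$-categories, so all constructions are derived. Complexes are graded homologically, their shift is $[1]$, and $\map(X,Y)$ is the mapping complex. An additive category is viewed as a dg category concentrated in degree zero. For a small dg category $R$ we write $D(R)$ for the derived category of right modules and $\Perf R$ for the perfect ones.

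A small dg category $\X$ is \emph{stable} if it is pretriangulated and idempotent complete. Its homotopy category is $h\X$. If $\X'\subseteq\X$ is thick, then $\X/\X'$ denotes the idempotent completion of the Verdier quotient, and the sequence $\X'\to\X\to\X/\X'$ is called \emph{exact}. For $X,Y\in\X$ one has
\begin{equation}\label{quot}
\map_{\X/\X'}(X,Y)=\colim_{Y'\to Y,\ Y'\in\X'}\map_\X(X,\cone(Y'\to Y)),
\end{equation}
and the colimit is filtered. ``Generated'' means generated as a thick subcategory.

\begin{lem}\label{crit}
Let $R\to R_1$ be a dg functor which is bijective on objects, and let $\mathscr G$ be a thick subcategory of $\Perf R$ which maps to zero in $\Perf R_1$. Suppose that for every object $Y$ the $R$-module $R_1(-,Y)$ is a filtered colimit of modules $P_\alpha$ under $R(-,Y)$, with $\cone(R(-,Y)\to P_\alpha)\in\mathscr G$. Then $\mathscr G\to\Perf R\to\Perf R_1$ is exact.
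\end{lem}

\begin{proof}
The module $R_1(-,Y)$ is right orthogonal to $\mathscr G$ by adjunction. The cone of $R(-,Y)\to R_1(-,Y)$ lies in the localizing subcategory generated by $\mathscr G$. Hence $D(R_1)$ is the quotient of $D(R)$ by this subcategory. Now pass to compact objects~\cite{N1}.
\end{proof}

\subsection{Homotopy $K$-theory}
For a stable dg category $\X$ put $\X[t]=\Perf(\X\otimes\Z[t])$. The spectrum $\KH(\X)$ is the realization of the nonconnective $K$-theory of $\X\otimes\Z[\Delta^\bullet]$. We use four properties.

\begin{enumerate}
\item[(H1)] $\KH$ takes exact sequences to fibration sequences and commutes with filtered colimits~\cite{W,S2,BGT}. In particular it is additive. That is, a cofibre sequence $F'\to F\to F''$ of dg functors gives a natural homotopy $\KH(F')\simeq\KH(F)-\KH(F'')$, which for $F'=0$ comes from the equivalence $F\simeq F''$.
\item[(H2)] $\KH(\X)\to\KH(\X[t])$ is an equivalence~\cite{W}.
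\item[(H3)] If the mapping complexes of $R$ have no negative homology, then $\KH(\Perf R)\to\KH(\Perf H_0R)$ is an equivalence. This is~\cite[3.14]{LT} for dg algebras, and follows for dg categories by a filtered colimit.
\item[(H4)] Let $\X$ and $\Y$ have bounded $t$-structures. A $t$-exact dg functor $\X\to\Y$ which is an equivalence on hearts induces an equivalence on $\KH$. This follows from Efimov's theorem~\cite{E} that the realization functor $D^b(\X^\heartsuit)\to\X$ induces an equivalence of $\KH$-spectra.
\end{enumerate}

\subsection{The abelian envelope}
Let $\T$ be a triangulated category. Denote by $\Mod\T$ the category of additive functors $\T^{\rm op}\to\mathrm{Ab}$, and by $\fp\T$ the finitely presented ones. We identify an object of $\T$ with the module it represents.

The following facts are due to Freyd~\cite{Fr}; see also~\cite[Chapter~5]{N2}. The category $\fp\T$ is abelian, and $\T\to\fp\T$ is the universal homological functor. The objects of $\T$ are projective and injective. Every object of $\fp\T$ has the form
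$$M_\Delta=\coker g\cong\operatorname{im}h$$
for a distinguished triangle $\Delta=(X\xrightarrow fY\xrightarrow gZ\xrightarrow h\Sigma X)$. An exact functor $F$ of triangulated categories induces exact functors $F_!$ on $\fp$ and on $\Mod$. We put
$$\N(\T)=\Perf\T,\qquad\D(\T)=D^b(\fp\T),\qquad\St(\T)=\D(\T)/\N(\T).$$
Thus $\D(\T)\subseteq D(\T)$ consists of the complexes with bounded, finitely presented homology. The category $h\St(\T)$ is the idempotent completion of the stable category of the Frobenius category $\fp\T$~\cite{KV}. The functor $\sigma$ induces a dg autoequivalence of $\D(\T)$, which should not be confused with $[-1]$.

Let $C_\Delta\in\N(\T)$ be the complex $X\to Y\to Z$ in degrees $2,1,0$. Its only homology modules are $H_0=M=M_\Delta$ and $H_2=\ker f$. We identify the latter with $\sigma M$ by means of $\sigma h:\sigma Z\to X$. Truncation gives a triangle in $h\D(\T)$,
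\begin{equation}\label{heller}
\sigma M[2]\to C_\Delta\to M\xrightarrow{\theta_M}\sigma M[3].
\end{equation}

\begin{lem}[Heller~\cite{He}]\label{theta}
The maps $\theta_M$ do not depend on $\Delta$. They define an isomorphism of exact functors $\theta:\mathrm{id}\to\sigma[3]$ on $h\St(\T)$, which is preserved by exact functors of triangulated categories.
\end{lem}

\begin{proof}
A map $M_\Delta\to M_{\Delta'}$ lifts to a commutative square from $g$ to $g'$, and this extends to a morphism of triangles. So $\theta_M$ is independent of $\Delta$ and natural in $M\in\fp\T$. It is invertible in $\St(\T)$ because $C_\Delta$ is perfect. It is clearly preserved by exact functors. It remains to check that $\theta$ commutes with $[1]$.

Unroll $\Delta$ to an acyclic complex $E$ with $(E_2,E_1,E_0)=(X,Y,Z)$, $E_{n+3}=\sigma E_n$ and $d_{n+3}=\sigma d_n$. Every acyclic complex with this periodicity gives an exact sequence
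$$0\to\sigma\coker d_1\to E_2\to E_1\to E_0\to\coker d_1\to0.$$
Apply this to the three terms of $0\to E\to\cone(1_E)\to E[1]\to0$. The cokernels form an exact sequence $0\to M\to P\to M_1\to0$ with $P$ projective, and the five-term sequences form a short exact sequence. We thus get a morphism of cofibre sequences in $\D(\T)$ from $M\to P\to M_1$ to its image under $\sigma[3]$. The complex $E[1]$ is the unrolling of the distinguished triangle $(-g,-h,-\Sigma f)$. Hence the outer components of this morphism are $\theta_M$ and $\theta_{M_1}$. So $\theta$ commutes with the connecting map $M_1\to M[1]$. That map is invertible in $\St(\T)$, and the claim follows by naturality.
\end{proof}

\section{Isomorphisms in the homotopy category}\label{iso}

We first express $\KH(\X)$ through the categories attached to $h\X$.

\begin{lem}\label{res}
Let $\X$ be a stable dg category and $\T=h\X$. There are a dg functor $r_\X:\D(\T)\to\N(\T)$ and a transformation $r_\X\to\mathrm{id}$ of endofunctors of $\D(\T)$, both natural in $\X$, with the following properties.

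$(a)$ $\KH(\X)$ is naturally equivalent to the cofibre of $\KH(r_\X)$.

$(b)$ If $\Delta$ is the triangle of a cofibre sequence in $\X$, then $r_\X(M_\Delta)\cong C_\Delta$, and $r_\X(M_\Delta)\to M_\Delta$ is the projection to $H_0$. This identification is compatible with morphisms of cofibre sequences and with dg functors.
\end{lem}

\begin{proof}
Let $\X_+$ have the objects of $\X$ and the mapping complexes $\tau_{\geq0}\map(X,Y)$. Then $H_0\X_+=\T$, and the standard $t$-structure on $D(\X_+)$ has heart $\Mod\T$. Write $\widehat Y$ for the $\X_+$-module represented by $Y$. Let $\mathrm{Ac}\subseteq D(\X_+)$ consist of the modules with bounded, finitely presented homology.

For a cofibre sequence $X\to Y\to Z$, the long exact homology sequence shows that the total cofibre of $\widehat X\to\widehat Y\to\widehat Z$ is $M_\Delta$, placed in degree zero. Hence $\mathrm{Ac}$ lies in $\Perf\X_+$ and maps to zero in $\Perf\X\simeq\X$. The module $\map(-,Y)$ is the colimit of the modules $\tau_{\geq-n}\map(-,Y)$, and each of these differs from $\widehat Y$ by an object of $\mathrm{Ac}$. By Lemma~\ref{crit} the sequence
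$$\mathrm{Ac}\to\Perf\X_+\to\X$$
is exact.

Restriction of scalars $\res:\D(\T)\to\mathrm{Ac}$ is a $\KH$-equivalence by (H4). Extension of scalars $\Perf\X_+\to\N(\T)$ is a $\KH$-equivalence by (H3). We put $r_\X(N)=\res N\otimes_{\X_+}\T$ and let $r_\X\to\mathrm{id}$ be the counit. This gives (a). Extending scalars in the total cofibre above gives (b). The same description shows that, for a dg functor $F$, the canonical map $F_!\res\to\res F_!$ is an equivalence on each $M_\Delta$, hence on $\D(\T)$. This gives naturality.
\end{proof}

The next statement is the basis of our construction. Note that $\theta$ is not assumed to lift to the dg level.

\begin{prop}\label{main}
Let $F,G:\X\to\Y$ be dg functors between stable dg categories, and let $\theta:hF\to hG$ be an isomorphism of exact functors. Then there is a homotopy $\KH(\theta):\KH(F)\simeq\KH(G)$ such that:

$(a)$ $\KH(\theta)$ is functorial with respect to those morphisms of diagrams $\X\rightrightarrows\Y$ which respect $\theta$. In particular $\KH(V\theta U)\simeq\KH(V)\KH(\theta)\KH(U)$ for dg functors $U,V$.

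$(b)$ If $\theta=h\varphi$ for an equivalence $\varphi:F\to G$ of dg functors, then $\KH(\theta)\simeq\KH(\varphi)$, functorially in $\varphi$.
\end{prop}

\begin{proof}
By Lemma~\ref{res}, $F$ gives a morphism of arrows $r_\X\to r_\Y$. It consists of the functors $F_!$ on $\D$ and on $\N$, together with an equivalence $\alpha_F:r_\Y F_!\to F_!r_\X$. The same holds for $G$. We shall construct a homotopy between the two induced morphisms of arrows $\KH(r_\X)\to\KH(r_\Y)$, and then pass to cofibres.

The functors $F_!$ and $G_!$ depend only on the ordinary additive functors $hF$ and $hG$. So $\theta$ induces equivalences of dg functors $\theta_!:F_!\to G_!$ on both $\D$ and $\N$. These give the required homotopies on sources and on targets. What is missing is a homotopy, after applying $\KH$, between the two equivalences
$$v_0=(\theta_!r_\X)\circ\alpha_F,\qquad v_1=\alpha_G\circ(r_\Y\theta_!):\ r_\Y F_!\to G_!r_\X$$
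of dg functors $\D(h\X)\to\N(h\Y)$.

Evaluate them on a module $M\in\fp h\X$. By Lemma~\ref{res}(b), the complex $r_\Y F_!M$ has homology $F_!M$ in degree $0$ and $\sigma F_!M$ in degree $2$, naturally in $M$. On $H_0$ both $v_0$ and $v_1$ induce $\theta_!:F_!M\to G_!M$. On $H_2$ they induce the two composites
$$\sigma F_!M\cong F_!\sigma M\xrightarrow{\theta_!}G_!\sigma M,\qquad
\sigma F_!M\xrightarrow{\sigma\theta_!}\sigma G_!M\cong G_!\sigma M.$$
These are equal because $\theta$ commutes with suspension. So $v_0^{-1}(v_1-v_0)$ vanishes on the homology of $r_\Y F_!M$. As there are only two homology modules, its square is zero in the homotopy category. It follows that
$$v(t)=v_0+t(v_1-v_0),$$
a transformation of dg functors $\D(h\X)\to\N(h\Y)[t]$, is invertible on modules. Hence it is an equivalence.

Let $e_0,e_1:\N(h\Y)[t]\to\N(h\Y)$ be the evaluations at $0$ and $1$. By (H2), $\KH(e_0)$ and $\KH(e_1)$ are retractions of one and the same equivalence, so they are canonically homotopic as retractions. Since $e_iv(t)=v_i$, we get a homotopy between the paths $\KH(v_0)$ and $\KH(v_1)$ relative to their endpoints. This completes the construction.

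No choices were made, and each step is functorial in $(\X,\Y,F,G,\theta)$. This proves (a). In case (b), $\varphi$ gives a path between the two morphisms of arrows $r_\X\to r_\Y$, with components $\theta_!$ on source and target. This amounts to a homotopy $v_0\simeq v_1$. It identifies $v(t)$ with the constant family, and therefore identifies the homotopy just constructed with its own image under $\KH$.
\end{proof}

\begin{cor}\label{gen}
In Proposition~\ref{main}, let $\varphi:F\to G$ be an equivalence of dg functors such that $h\varphi$ and $\theta$ agree on a set of objects generating $\X$. Then $\KH(\theta)\simeq\KH(\varphi)$, functorially in these data.
\end{cor}

\begin{proof}
The endomorphism $\nu=\theta^{-1}h\varphi-1$ of $hF$ commutes with suspension. An endomorphism of a triangle which vanishes on two terms has square zero on the third. So the objects on which $\nu$ is nilpotent form a thick subcategory, which must be all of $h\X$. Hence $\theta(1+t\nu)$ is an isomorphism of exact functors $h\X\to h(\Y[t])$. Its values at $t=0$ and $t=1$ are $\theta$ and $h\varphi$. Apply Proposition~\ref{main}(a) to the two evaluations, and then use (H2) and Proposition~\ref{main}(b).
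\end{proof}

\section{The spectrum $\K(\T)$}

For the localization theorem we need the construction in slightly greater generality.

\begin{defs}
A \emph{Heller datum} $\HH$ consists of:
\begin{itemize}
\item[$\diamond$] dg functors $\N\xrightarrow c\D\xrightarrow q\St$ of stable dg categories, with $qc\simeq0$, which $\KH$ takes to a fibration sequence;
\item[$\diamond$] a dg autoequivalence $\sigma$ of $\D$;
\item[$\diamond$] an isomorphism of exact functors $\theta:hq\to h(q\sigma[3])$.
\end{itemize}
A morphism of Heller data is a morphism of the underlying diagrams of dg categories which respects $\theta$.
\end{defs}

The homotopy $\KH(\theta)$ is a nullhomotopy of $\KH(q)\circ(1-\KH(\sigma[3]))$. It therefore determines a lift
$$\rho_\HH:\KH(\D)\to\KH(\N)$$
of $1-\KH(\sigma[3])$ through $\KH(c)$. We let $\K(\HH)$ be the cofibre of $\rho_\HH$. By Proposition~\ref{main}(a) this is a functor of $\HH$. By (H1) it takes a termwise exact sequence of Heller data to a fibration sequence.

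\begin{defs}
For a triangulated category $\T$, let $\HH(\T)$ be the Heller datum formed by $\N(\T)\to\D(\T)\to\St(\T)$, the functor $\sigma$, and the isomorphism of Lemma~\ref{theta}. The \emph{$K$-theory spectrum} of $\T$ is
$$\K(\T)=\K(\HH(\T)).$$
\end{defs}

This is a functor on $\Tri$. The next lemma is our only means of computing $\rho$.

\begin{lem}\label{euler}
Let $\HH$ be a Heller datum, let $p:\X\to\D$ and $f:\X\to\N$ be dg functors, and let
$$cf\to p\xrightarrow\varphi\sigma p[3]$$
be a cofibre sequence of dg functors. Suppose that $q\varphi_X=\theta_{pX}$ in $h\St$ for all $X$ in a set generating $\X$. Then $\rho_\HH\circ\KH(p)\simeq\KH(f)$, functorially in these data.
\end{lem}

\begin{proof}
Additivity shows that $\KH(f)$ is a lift of $\KH(p)-\KH(\sigma p[3])$ through $\KH(c)$. By naturality of additivity along $q$, it is the lift determined by the homotopy $\KH(q\varphi)$. By Proposition~\ref{main}(a), $\rho_\HH\circ\KH(p)$ is the lift of the same map determined by $\KH(\theta p)$. These two homotopies agree by Corollary~\ref{gen}.
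\end{proof}

\begin{prop}\label{elem}
The functor $\K$ commutes with filtered colimits and is invariant under idempotent completion. There is a natural homomorphism $K_0(\T)\to\K_0(\T)$.
\end{prop}

\begin{proof}
The categories $\fp\T$, $\N(\T)$ and $\D(\T)$ commute with filtered colimits and do not change under idempotent completion. This gives the first two claims. Each $X\in\T$ has a class in $\KH_0(\N(\T))$. The cofibre sequence $C_\Delta\to M_\Delta\to\sigma M_\Delta[3]$ defines a cofibre sequence of dg functors on $\Perf\Z$. So Lemma~\ref{euler} gives $\rho[M_\Delta]=[C_\Delta]=[X]-[Y]+[Z]$, and this class vanishes in $\K_0(\T)$.
\end{proof}

\section{The comparison theorem}

\begin{thm}\label{comp}
For a pretriangulated dg category $\X$ there is an equivalence $\K(h\X)\simeq\KH(\X)$, natural in $\X$.
\end{thm}

\begin{proof}
Both sides are invariant under idempotent completion, so we may assume that $\X$ is stable. Put $\T=h\X$. By Lemma~\ref{res}(b), the fibre of $r_\X\to\mathrm{id}$ is a dg functor whose restriction to $\fp\T$ is naturally isomorphic to $M\mapsto\sigma M[2]$. Here we identify $H_2(C_\Delta)$ with $\sigma M_\Delta$ as in~\eqref{heller}.

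A dg functor on the bounded derived category of an abelian category is determined by its restriction to that abelian category. Indeed, the derived category is obtained from the free pretriangulated category on it by killing the short exact sequences. Hence the fibre is equivalent to $\sigma[2]$, and we get a cofibre sequence
$$c\,r_\X\to\mathrm{id}\xrightarrow\varphi\sigma[3]$$
with $\varphi_M=\theta_M$ for every module $M$. By Lemma~\ref{euler}, $\rho\simeq\KH(r_\X)$. Now apply Lemma~\ref{res}(a). Every step is natural in $\X$.
\end{proof}

For an exact category $\E$, let $\KH(\E)$ be the homotopy $K$-theory of its bounded derived dg category.

\begin{cor}\label{quillen}
For every exact category $\E$ one has $\K(D^b(\E))\simeq\KH(\E)$. Suppose that $\E$ is a full subcategory of a noetherian abelian category $\A$, closed under extensions and under kernels of epimorphisms, and that every object of $\A$ has a finite resolution by objects of $\E$. Then $\K(D^b(\E))$ is Quillen's $K(\E)$.
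\end{cor}

\begin{proof}
The first claim is a case of the theorem. Under the stated hypotheses $D^b(\E)\simeq D^b(\A)$, and $K(\E)\simeq K(\A)$ by the Resolution Theorem. For a noetherian abelian category the negative $K$-groups vanish~\cite{S2} and $K$-theory is invariant under polynomial extensions~\cite{MS,AGH}. So $K(\A)\simeq\KH(\A)$.
\end{proof}

Thus Quillen's $K$-theory of coherent sheaves on a noetherian scheme is a functor of the triangulated category $D^b(\mathrm{coh}\,X)$. For an arbitrary exact category, the map from nonconnective $K$-theory to $\K(D^b(\E))$ is an equivalence with $\Z/l$-coefficients if $l$ is invertible on $\E$. It is an equivalence after inverting $l$ if $l$ is nilpotent on $\E$. Both statements follow from the corresponding facts about $\KH$~\cite{W,T}.

\section{The localization theorem}

\begin{thm}\label{loc}
Let $\T'$ be a thick subcategory of a triangulated category $\T$, and let $\T''=\T/\T'$. Then
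$$\K(\T')\to\K(\T)\to\K(\T'')$$
is a fibration sequence.
\end{thm}

The proof occupies this section. The sequence $\HH(\T')\to\HH(\T)\to\HH(\T'')$ is not termwise exact in general. We measure its failure by a Heller datum $\HH_0$, and then show that $\rho_{\HH_0}$ is an equivalence.

Write $\D,\D',\D''$ for $\D(\T),\D(\T'),\D(\T'')$, and similarly for $\N$ and $\St$. Let $S$ be the class of morphisms of $\T$ whose cone lies in $\T'$. For each $s\in S$ choose a distinguished triangle
$$\Delta_s=(Z\xrightarrow uX\xrightarrow sY\xrightarrow w\Sigma Z),\qquad Z\in\T'.$$
Put $M_s=M_{\Delta_s}=\coker s\subseteq\Sigma Z$, and let $P_s\in\N$ be the complex $X\to Y$ in degrees $1,0$. Up to isomorphism, the $M_s$ are exactly the finitely presented submodules of objects of $\T'$. Let $L$ be the Serre subcategory of $\fp\T$ generated by $\T'$.

\subsection{The datum $\HH_0$}

\begin{lem}\label{red}
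$(a)$ The functors $\D\to\D''$, $\N\to\N''$ and $\St\to\St''$ are quotient functors. Denote their kernels by $\D_L,\N_L,\St_L$. Then $\D_L$ consists of the complexes with homology in $L$, and $\N_L$ is generated by the $P_s$.

$(b)$ The functors $\D'\to\D_L$, $\N'\to\N_L$ and $\St'\to\St_L$ are fully faithful.

$(c)$ Every $N\in L$ has a resolution $0\to M_{s_1}\to M_{s_0}\to N\to0$.
\end{lem}

\begin{proof}
(a) Homological functors on $\T''$ are the same as homological functors on $\T$ which vanish on $\T'$. So $\fp\T''=(\fp\T)/L$ by the universal property of the envelope. The claim for $\D$ follows by~\cite[3.2]{Mi}. The module $\T''(-,Y)$ is the filtered colimit of the $\T(-,Y_1)$ over the maps $Y\to Y_1$ in $S$. So the claim for $\N$ follows from Lemma~\ref{crit}. Finally, $\St''$ is the quotient of $\D$ by $\D_L$ and $\N$ together, so it is a quotient of $\St$.

(b) For the inclusion $i:\T'\to\T$, the functor $i_!:D(\T')\to D(\T)$ is fully faithful. This settles $\D$ and $\N$. Suppose a map $M\to N$ in $\fp\T'$ factors through a projective of $\fp\T$. Then it factors through any epimorphism $Z\to N$ with $Z\in\T'$. This settles $\St$.

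(c) Write $N$ as the image of a map $X\to Y$ in $\T$. This map vanishes in $\T''$, so it factors through some $Z\in\T'$. Then $N$ is a quotient of the image of $X\to Z$. That image, and the kernel of its projection to $N$, are finitely presented submodules of $Z$.
\end{proof}

The three kernels form a Heller datum $\HH_L$. The quotients
$$\N_0=\N_L/\N',\qquad\D_0=\D_L/\D',\qquad\St_0=\St_L/\St'$$
form a Heller datum $\HH_0$. In both cases the condition on $\KH$ follows from (H1) and the $3\times3$ lemma, and $\theta$ restricts to kernels and descends to quotients. We obtain fibration sequences
$$\K(\HH_L)\to\K(\T)\to\K(\T''),\qquad\K(\T')\to\K(\HH_L)\to\K(\HH_0).$$
It remains to prove that $\rho_{\HH_0}$ is an equivalence.

\subsection{The additive quotient}
Let $i^*$ be restriction of modules to $\T'$. Both $i_!$ and $i^*$ are exact. Denote by
$$\ell:D(\T)\to D(\T)/D(\T')=D(\Q)$$
the quotient functor, where $\Q$ is the full dg subcategory of the quotient on the objects of $\T$. As a complex of $\T$-modules,
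$$\ell N=\cone(i_!i^*N\to N).$$
For $W,Y\in\T$ put
$$I(W,Y)=(i_!i^*Y)(W)=\colim_{Z\to Y,\ Z\in\T'}\T(W,Z).$$
This colimit is filtered, and $\Q(W,Y)$ is the cone of $I(W,Y)\to\T(W,Y)$. Thus $\Q$ has only two homology bimodules. The first is $Q=H_0\Q$, the quotient of $\T$ by the ideal of maps factoring through $\T'$. The second is $V=H_1\Q=\ker(I\to\T)$. A map vanishes in $\T''$ exactly when it factors through $\T'$, so $Q\to\T''$ is faithful.

There is also the standard exact sequence of bimodules
$$\T(W,\sigma Y)\to\T''(W,\sigma Y)\xrightarrow\partial I(W,Y)\to\T(W,Y)$$
(compare~\cite{BIK}). To describe $\partial$, take a fraction $W\to Y_1\leftarrow\sigma Y$ and complete its denominator to a triangle $\sigma Y\to Y_1\to Z\to Y$. Then $\partial$ sends the fraction to the class of the pair $(W\to Y_1\to Z,\ Z\to Y)$. That $\partial$ is well defined and the sequence exact follows by extending commutative squares to morphisms of triangles. We get an exact sequence of $Q$-bimodules
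\begin{equation}\label{bimod}
0\to Q(W,\sigma Y)\to\T''(W,\sigma Y)\xrightarrow\partial V(W,Y)\to0.
\end{equation}
For $s:X\to Y$ in $S$, let $h_s$ be the cokernel of $Q(-,X)\to Q(-,Y)$.

\begin{lem}\label{emb}
$(a)$ The functor $\ell$ identifies $\N_0\subseteq\D_0$ with thick subcategories of $D(\Q)$.

$(b)$ $\ell M_s=h_s$ and $\ell P_s\otimes_\Q Q=h_s$, both concentrated in degree zero.
\end{lem}

\begin{proof}
(a) We have $\N/\N'=\Perf\Q$ by~\cite{N1}. It remains to show that $\D/\D'\to D(\Q)$ is fully faithful. Let $N_1\in\D$. The bounded complex $i^*N_1$ is a filtered colimit of complexes $N_\alpha$ of finitely presented $\T'$-modules, all in the same range of degrees. Every $N\in\D$ has a bounded below resolution by objects of $\T$. Hence
$$\colim_\alpha\map(N,N_\alpha)=\map(N,i_!i^*N_1).$$
For $N\in\D'$ the right side is $\map(N,N_1)$. So the system $N_\alpha\to N_1$ may be used to compute the colimit~\eqref{quot}. For arbitrary $N\in\D$ that colimit is then
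$$\map(N,\cone(i_!i^*N_1\to N_1))=\map_\Q(\ell N,\ell N_1).$$

(b) Since $M_s\subseteq\Sigma Z$, we have $i_!i^*M_s\subseteq i_!i^*\Sigma Z=\Sigma Z$. So $i_!i^*M_s\to M_s$ is injective, and its cokernel is $h_s$. Next, $\ell P_s\otimes_\Q Q$ is the complex $Q(-,X)\to Q(-,Y)$. Its differential is injective, because $Q\to\T''$ is faithful and $s$ is invertible in $\T''$.
\end{proof}

From now on we write $P_s$ for $\ell P_s$. Let $\N^\flat\subseteq\Perf Q$ be generated by the $h_s$. Lemma~\ref{crit} applies to $Q\to\T''$ just as it did to $\T\to\T''$. So the rows of the diagram
$$\begin{array}{ccccc}
\N_0&\to&\Perf\Q&\to&\N''\\
\big\downarrow&&\big\downarrow&&\big\|\\
\N^\flat&\to&\Perf Q&\to&\N''
\end{array}$$
are exact, where the vertical functors are $-\otimes_\Q Q$. By (H3) the left one is a $\KH$-equivalence. By Lemma~\ref{emb}(b), restriction of scalars takes $\N^\flat$ into $\D_0$. We define $p$ to be the composite
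$$p:\N_0\xrightarrow{-\otimes_\Q Q}\N^\flat\xrightarrow{\res}\D_0.$$

\begin{prop}\label{pequiv}
$\KH(p)$ is an equivalence.
\end{prop}

\begin{proof}
We must show that $\res:\N^\flat\to\D_0$ is a $\KH$-equivalence. These categories need not carry bounded $t$-structures, so we pass to the fibre product
$$\B=\D_L\times_{\D_0}\N^\flat.$$
Its objects are pairs $(N,P)$ together with an equivalence $\ell N\simeq\res P$. The proof has two steps.

I. The kernel of $\B\to\N^\flat$ is $\D'$, embedded by $N'\mapsto(N',0)$. Maps from $(N',0)$ to $(N_1,P_1)$ are the same as maps $N'\to N_1$. Filtered colimits commute with fibre products, so~\eqref{quot} gives
$$\map_{\B/\D'}((N,P),(N_1,P_1))=\map_{\D_0}(\ell N,\ell N_1)\times_{\map_\Q(P,P_1)}\map_Q(P,P_1).$$
By Lemma~\ref{emb}(a) this is $\map_Q(P,P_1)$. Moreover, the generators $h_s$ of $\N^\flat$ lift to the objects $(M_s,h_s)$. Hence $\D'\to\B\to\N^\flat$ is exact, and $\B$ is generated by $\D'$ and the $(M_s,h_s)$. Comparing with the exact sequence $\D'\to\D_L\to\D_0$, we see that it suffices to prove that $\B\to\D_L$ is a $\KH$-equivalence.

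II. Let $\mathscr L\subseteq\B$ consist of the pairs $(N,P)$ for which $N$ is a module in $L$, placed in degree zero. For such a pair $P$ has homology in degrees $0$ and $1$ only, since $\ell N$ does.

The cofibre of the unit $P\to P\otimes_\Q Q$ is $P\otimes_\Q V[2]$, which has no homology below degree $2$. As a map of $\Q$-modules, the unit is a section of the counit $P\otimes_\Q Q\to P$. So the cone $C$ of the counit has no homology below degree $3$. For two objects of $\mathscr L$, the fibre of
$$\map_\B((N,P),(N_1,P_1))\to\map_\D(N,N_1)$$
is the fibre of $\map_Q(P,P_1)\to\map_\Q(P,P_1)$, which is $\map_Q(C,P_1)$. This complex has no homology in degrees $\geq-1$. It follows that $\mathscr L\to L$ is fully faithful and that there are no negative extensions between objects of $\mathscr L$.

Given $N\in L$, take the resolution of Lemma~\ref{red}(c). Its first map lifts to a map $(M_{s_1},h_{s_1})\to(M_{s_0},h_{s_0})$, and the cone of this lift lies over $N$. Thus $\mathscr L\to L$ is an equivalence.

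The subcategory $\mathscr L$ is closed under extensions. It contains the cone of each of its monomorphisms and the fibre of each of its epimorphisms, as one sees in $\D_L$. By~\cite[1.3.13]{BBD} it is the heart of a bounded $t$-structure on the smallest triangulated subcategory containing it. A category with a bounded $t$-structure is idempotent complete (see~\cite{AGH}), so by step I this subcategory is all of $\B$. Now $\B\to\D_L$ is $t$-exact and an equivalence on hearts, and (H4) applies.
\end{proof}

\subsection{The inverse of $\rho_{\HH_0}$}
Recall that $c:\N_0\to\D_0$ is the inclusion.

\begin{prop}\label{phi}
There is a cofibre sequence of dg functors $c\to p\xrightarrow\varphi\sigma p[3]$ from $\N_0$ to $\D_0$ such that, for every $s\in S$, the map $\varphi_{P_s}$ is $\ell(\theta_{M_s})$ under the identification $p(P_s)=h_s=\ell M_s$.
\end{prop}

\begin{proof}
Let $c\to p$ be the unit $P\to P\otimes_\Q Q$. Its fibre is $P\otimes_\Q V[1]$. Tensor the sequence~\eqref{bimod} with $P\in\N_0$. The first term gives $\sigma p(P)$. The second gives zero, because $P$ maps to zero in $D(\T'')$. So there is a natural equivalence
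\begin{equation}\label{eqv}
P\otimes_\Q V\simeq\sigma p(P)[1],
\end{equation}
and this gives a cofibre sequence of the required form.

Now evaluate it at $P_s$. Since $Z\in\T'$, the inclusion of the subcomplex $X\to Y$ into $C_{\Delta_s}$ becomes an equivalence $P_s\simeq\ell C_{\Delta_s}$. By Lemma~\ref{emb}(b), $\ell$ takes the triangle~\eqref{heller} for $\Delta_s$ to a triangle
$$\sigma h_s[2]\to P_s\to h_s\xrightarrow{\ell\theta}\sigma h_s[3].$$
Our cofibre sequence gives a second triangle of this shape. Both are truncation triangles of $P_s$ in $D(\Q)$, with the same identification of $H_0$. So we only have to compare the two resulting isomorphisms
$$\sigma h_s\cong H_2(P_s)=\ker\bigl(V(-,X)\to V(-,Y)\bigr).$$

Let an element of $(\sigma h_s)(W)$ be represented by $y:W\to\sigma Y$. The isomorphism coming from~\eqref{eqv} is a connecting homomorphism, so it sends $y$ to $\pm\partial((\sigma s)^{-1}y)$. Up to signs, the denominator $\sigma s$ sits in the triangle
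$$\sigma X\xrightarrow{\sigma s}\sigma Y\xrightarrow{\sigma w}Z\xrightarrow uX.$$
Hence this element is, up to sign, the class in $I(W,X)$ of the pair $(\sigma w\circ y,\,u)$.

The isomorphism coming from~\eqref{heller} sends $y$ to the cycle $\sigma w\circ y\in\T(W,Z)$ in degree $2$ of $C_{\Delta_s}$. We have $I(W,Z)=\T(W,Z)$. So in the cone of $i_!i^*C_{\Delta_s}\to C_{\Delta_s}$ this cycle is homologous, up to sign, to its image in $I(W,X)$ under $u$. That image is again the class of $(\sigma w\circ y,\,u)$.

All the signs come from the conventions for rotations and cones, and do not depend on $s$. Replacing~\eqref{eqv} by its negative if necessary, we get $\varphi_{P_s}=\ell(\theta_{M_s})$ for every $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loc}]
The objects $P_s$ generate $\N_0$. By Proposition~\ref{phi}, Lemma~\ref{euler} applies to $\HH_0$ with $\X=\N_0$ and $f=\mathrm{id}$. It gives $\rho_{\HH_0}\circ\KH(p)\simeq\mathrm{id}$. By Proposition~\ref{pequiv}, $\rho_{\HH_0}$ is an equivalence. Thus $\K(\HH_0)=0$, as required.
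\end{proof}

Together with Theorem~\ref{comp} and Proposition~\ref{elem}, this proves the first theorem of the introduction.

\section{Concluding remarks}

The usual consequences of localization now hold for arbitrary triangulated categories.

\begin{cor}\label{add}
$(1)$ If $\T$ has a semiorthogonal decomposition into $\T_1$ and $\T_2$, then the two projections induce an equivalence $\K(\T)\simeq\K(\T_1)\times\K(\T_2)$.

$(2)$ Suppose that an exact functor $\T\to\mathscr U$ restricts to a functor of thick subcategories $\T'\to\mathscr U'$ which is an equivalence up to direct summands. Then the square formed by $\K(\T)$, $\K(\mathscr U)$, $\K(\T/\T')$ and $\K(\mathscr U/\mathscr U')$ is homotopy cartesian.
\end{cor}

\begin{proof}
In (1), one projection identifies $\T/\T_1$ with $\T_2$, and the other splits the fibration sequence of Theorem~\ref{loc}. In (2), the map between the two fibration sequences is an equivalence on fibres by Proposition~\ref{elem}.
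\end{proof}

We can now prove the second theorem of the introduction. Let $\mathbf B$ be a triangulated d\'erivateur. The category $\mathbf B_{\Delta^1}$ is equivalent to the category of cofibre sequences in $\mathbf B$. It has a semiorthogonal decomposition whose projections are the source and the cone, both with values in $\mathbf B_0$. So Corollary~\ref{add}(1) is the additivity theorem in the form of~\cite{G,Ma}. A localization sequence of triangulated d\'erivateurs is a Verdier sequence on underlying categories, so localization is Theorem~\ref{loc}. Comparison is Corollary~\ref{quillen}.

The definition also allows computations in which no model is used.

\begin{exs}
(1) Let $k$ be an algebraically closed field. Let $\T$ be an idempotent complete $k$-linear triangulated category with finite-dimensional $\Hom$-spaces and with $n$ indecomposable objects up to isomorphism. By d\'evissage, $\KH(\D(\T))\simeq K(k)^n$, with the simple modules as a basis. Since $\KH$ ignores nilpotent ideals, $\KH(\N(\T))\simeq K(k)^n$, with the indecomposables as a basis. Write each simple module as $M_\Delta$ and apply Lemma~\ref{euler} with $\X=\Perf k$. We find that $\K(\T)$ is the cofibre of the endomorphism of $K(k)^n$ given by the integer matrix with columns $[X]-[Y]+[Z]$.

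(2) Let $\T$ be the category of finitely generated free $\Z/4$-modules with the triangulation of~\cite{MSS}, which has no model. Here $\Sigma=\mathrm{id}$, and $(2,2,2)$ is a distinguished triangle. The groups $\KH_n(\D(\T))$ and $\KH_n(\N(\T))$ are both isomorphic to $K_n(\mathbf F_2)$. They vanish for $n<0$ and are finite of odd order for $n>0$. Since $\KH(c)\rho\simeq2$, the map $\rho$ is bijective in these degrees. In degree zero, $\rho[\Z/2]=[\Z/4]$ is a generator. So $\K(\T)=0$.
\end{exs}

Our theory is not the $K$-theory of d\'erivateurs defined in~\cite{G,Ma}, and it cannot recover $K(\E)$ for every exact category, by~\cite{S1}. Also, $K_0(\T)\to\K_0(\T)$ need not be bijective, just as $K_0\to\KH_0$ need not be. We have compared $\K$ only with dg models. For those, Theorem~\ref{comp} and (H4) give a theorem of the heart. We have not proved it in general.

\begin{question}
Let $\T$ be a triangulated category with a bounded $t$-structure and heart $\A$, not assumed to have a model. Is $\K(\T)\simeq\KH(\A)$?
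\end{question}

\end{document}
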